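# Rational vertex operator algebras have no moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every formal or holomorphic deformation of a strongly rational vertex operator algebra is trivial. We deduce that every such algebra is defined over a number field, and that there are only countably many of them. Only finitely many have a given graded dimension and a given bound on the weights of strong generators. The proof plays the quasi-modularity of $A$-cycle integrals against a growth estimate for vertex operators in holomorphic families.

## 1. Introduction

Li and Zhou [LZ] introduced regularized integrals to study chiral conformal field theories and their deformations. Two of their observations are our starting point. Commutators of ordered $A$-cycle integrals are residues, and the failure of an $A$-cycle integral to be modular is again a residue. We use these facts to answer a basic question about chiral theories: can the operator products of a rational theory be deformed at all?

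Call a vertex operator algebra (VOA) $V$ **regular** if it is simple, rational, $C_2$-cofinite and of CFT type. The strongly rational VOAs are the self-contragredient regular ones.

A **formal deformation** of $V$ is a VOA structure over $\mathbb C[[t]]$ on $\bigoplus_n V_n[[t]]$, with the given grading and vacuum, which reduces to $V$ at $t=0$. A **holomorphic family** is a family of VOA structures on a fixed graded space with fixed vacuum, whose products and conformal vector depend holomorphically on a point of a complex manifold. The central charge may vary.

**Theorem A.** *Let $V$ be regular. Every formal deformation of $V$ is trivial. Every holomorphic family with a fibre $V$ is trivial near that fibre.*

**Theorem B.** *Fix $d$ and a sequence $(d_n)$. Up to isomorphism, only finitely many regular VOAs have $\dim V_n=d_n$ for all $n$ and are strongly generated in weights at most $d$.*

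**Theorem C.** *Every regular VOA has a form over a number field. There are only countably many regular VOAs up to isomorphism.*

We assume neither unitarity nor rationality of the other fibres.

### Previous results

It has been believed since the 1990s that strongly rational theories are isolated; see [Hu, Problems 4.1 and 4.2]. Linshaw and Qi [LQ] call the statement that their deformations are trivial the *deformation rigidity conjecture*. It was known for particular algebras, by explicit computation of first-order deformations:

* affine VOAs at positive integral level [LQ];
* the Virasoro minimal models $M(2,2n+1)$ [BN];
* all Virasoro minimal models [PR].

The strongest general result I know lies one cohomological degree lower. Han [Han] proved that all derivations of a regular VOA are inner. To my knowledge, Theorems A–C were open even for holomorphic VOAs.

Theorem A concerns actual families. I do not prove that the second cohomology of $V$ vanishes: a first-order deformation that extends to no formal family is not excluded.

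### Method

Section 3 shows that, in suitable bases, the modes of a holomorphic family and their derivatives in the parameter grow polynomially with the weight.

Let $W$ be the leading term of such a family, a deformation over $\mathbb C[\varepsilon]/(\varepsilon^2)$. The vector $\varepsilon\mathbf 1$ defines a class in a first homology group (Section 4). If that class vanished, there would be $A$-cycle integrals whose modular anomalies have poles of arbitrarily high order at the cusp. This contradicts the growth bound (Section 5). Semisimplicity then turns the nonzero class into a trivialization of $W$ (Section 6). Section 7 deduces the theorems.

The idea that the non-modularity of $E_2$ kills an obstruction appears, for derivations, in [Han]. There the cusp is controlled by finite generation of the torus coinvariants. The analogous finiteness for first chiral homology is known only under extra hypotheses [vEH], and our growth bound replaces it. Our chains are modelled on the chiral complex of [BD]. The last step of Section 6 is modelled on the comparison of basic and reduced cochains in [BKV].

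## 2. Conventions and quoted results

Throughout, $V$ is regular. Write $Y(a,z)=\sum a_{(n)}z^{-n-1}$ and $T=L_{-1}$. For homogeneous $a$, the mode $a_m=a_{(m+\operatorname{wt}a-1)}$ lowers weight by $m$. Put
$$o(a)=a_0,\qquad \mathcal Y(a,z)=\sum_m a_mz^{-m},\qquad Y[a,s]=Y(e^{sL_0}a,e^s-1).$$
By [Zhu], $Y[\,\cdot\,,s]$ is a vertex algebra structure with translation operator $L[-1]=L_{-1}+L_0$ and a grading $L[0]$.

For $f\in\mathbb C[z^{\pm1},w^{\pm1},(z-w)^{-1}]$, the Jacobi identity reads
$$\mathrm{CT}_z\big(\iota_{z>w}f\,\mathcal Y(a,z)\mathcal Y(b,w)-\iota_{w>z}f\,\mathcal Y(b,w)\mathcal Y(a,z)\big)=\mathcal Y\big(\operatorname{Res}_s f(we^s,w)Y[a,s]b,\,w\big).\tag{1}$$
Here $\mathrm{CT}$ is the constant term and $\iota$ indicates the domain of expansion.

We use the following results.

**(F1)** [ABD] Every weak $V$-module is a direct sum of irreducible ordinary modules.

**(F2)** [Zhu, DLM] There are finitely many irreducible modules $M$. Their lowest weights and the central charge $c$ are rational. The series $Z_M(u)=\operatorname{tr}_M o(u)q^{L_0-c/24}$, with $q=e^{2\pi i\tau}$, converge on the upper half-plane. There is a representation $\Theta$ of $SL_2(\mathbb Z)$ such that, for $u$ of $L[0]$-weight $p$,
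$$Z_M(u)(\gamma\tau)=(\gamma_{21}\tau+\gamma_{22})^p\sum_{M'}\Theta(\gamma)_{MM'}Z_{M'}(u)(\tau).$$

**(F3)** [Han, Theorem 1.1] If $j\in V_1$ and $j_{(0)}=0$ on $V$, then $j=0$.

**(F4)** (Matrix Fejér–Riesz theorem [Ro].) A matrix trigonometric polynomial that is positive definite on a circle equals $G^*G$ there, for a matrix polynomial $G$ invertible on the closed disc.

Since $V$ is simple, every nonzero homogeneous vector is carried to a nonzero multiple of $\mathbf 1$ by some product of modes. Consequently, a vector of positive weight killed by all weight-lowering modes is zero.

## 3. Polynomial bounds in holomorphic families

For $l\ge1$, let $\hat v_m(t)$ be the compression to $V_{\le l}$ of the mode $v_m$ of the deformed structure. Call a formal deformation **tame** if the following holds. For each $l$ there are an inner product on $V_{\le l}$ with orthogonal weight spaces, and an invertible weight-preserving $G_l(t)\in\operatorname{End}(V_{\le l})[[t]]$, such that
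$$\big\|[t^i]\,G_l\,\hat v_m\,G_l^{-1}\big\|\le C\,l^C,$$
where $C$ depends only on $v\in V$ and $i\geq 0$. Tameness is preserved by formal graded changes of basis.

**Proposition 3.1.** *The Taylor expansion of a holomorphic family over a disc with central fibre $V$ is tame.*

Choose $d\geq1$ with $V_n\subset C_2(V)$ for $n>d$. Let $X$ be a homogeneous basis of $V_1\oplus\dots\oplus V_d$. Ordered monomials in the creation modes of $X$ span $V$, so
$$\dim V_{\le l}\le e^{C_0\sqrt l}.\tag{2}$$
Reordering finitely many terms of the normally ordered product gives, for $\operatorname{wt}a\geq1$,
$$(a_{(-1)}b)_m=\sum_{n\le0}a_nb_{m-n}+\sum_{n>0}b_{m-n}a_n+\sum_{j\ge0}c_j\,(a_{(j)}b)_m ,\tag{3}$$
with $c_j$ depending only on $j$ and $\operatorname{wt}a$. In each product the intermediate weight is at most the initial or the final weight. Hence (3) also holds for the compressions, with $O(l)$ nonzero terms.

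**Lemma 3.2.** *For each homogeneous $v$ there are a constant $C$ and a neighbourhood of $t=0$, both independent of $l$, on which the following holds. If a norm on $V_{\le l}$ satisfies $\|\hat a_m\|\le\kappa\rho^{\operatorname{wt}a}$ for all $a\in X$ and all $m$, where $\kappa,\rho\ge1$, then*
$$\|\hat v_m\|\le C(l\kappa)^C\rho^{\operatorname{wt}v}.$$
*If $\operatorname{wt}v>d$, the exponent of $\rho$ can be lowered by one.*

*Proof.* This is clear for $\operatorname{wt}v\le d$. Otherwise, near $t=0$, the vector $v$ is a combination with holomorphic coefficients of products $a_{(-2)}b=(Ta)_{(-1)}b$ with $\operatorname{wt}a+\operatorname{wt}b=\operatorname{wt}v-1$. Apply (3), the identity $(Ta)_n=-(n+\operatorname{wt}a)a_n$, and induction on the weight. ∎

The next proof combines the sorting argument of [GN] with the norms of [RS].

**Lemma 3.3.** *There are $r>0$ and $\Lambda\le Cl^C$ such that, for each $l$ and each $|t|\le r$, products of $n$ operators $\hat a_m(t)$ with $a\in X$ are $O(\Lambda^n)$ as $n\to\infty$.*

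*Proof.* Choose $r$ so that Lemma 3.2 applies to a basis of $V_{\le2d}$. Let $p_j$ be the projection onto $V_j$. For $\sigma,\rho\ge1$, define the *letters*
$$\rho^{-\operatorname{wt}a}\,\hat a_mp_j\quad(m\ne0),\qquad \sigma^{-1}\rho^{-\operatorname{wt}a}\,\hat a_0p_j\qquad(a\in X).$$
Call $\rho$ *admissible* if the letters generate a bounded semigroup. Large $\rho$ is admissible, and increasing $\rho$ preserves admissibility.

Let $\rho$ be admissible. Take the norm $\sup_w|wv|$, where $w$ runs over the monoid generated by the letters and the $p_j$. Each letter and each $p_j$ then has norm at most $1$, so Lemma 3.2 applies with $\kappa=(l+1)\sigma$. Put $\eta=C(l\kappa)^C/\rho$, with $C$ large and independent of $l,t,\sigma,\rho$. We make two observations.

(i) A nonzero product of two letters with mode numbers $m>n$, from left to right, can be reversed with an error of norm at most $\eta$. Indeed, reversal lowers the intermediate weight, so the truncation does not interfere. The commutator involves only vectors of weight less than $\operatorname{wt}a+\operatorname{wt}b$.

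(ii) A product of two zero-mode letters has norm at most $(C\sigma+2l)/\sigma^2+\eta$. To see this, solve (3) with $m=0$ for $a_0b_0$. There are at most $2l$ products of nonzero modes. The vector $a_{(-1)}b$ either lies in the span of $X$ or has weight greater than $d$. In the second case Lemma 3.2 gains a factor $\rho^{-1}$, as it does for the terms $a_{(j)}b$.

Fix $\sigma$ to be a constant multiple of $l$ with $(C\sigma+2l)/\sigma^2\le1/4$. Put $K=2l+2$. Use (i) to sort a word of length $K$ so that the mode numbers increase from left to right. A nonzero sorted word has at most $l$ lowering letters and at most $l$ raising letters. It therefore has two adjacent zero modes. So every word of length $K$ has norm at most $1/4+(K^2+1)\eta$.

This is at most $1/2$ once $\rho\ge\rho_0$, for some $\rho_0\geq2$ polynomial in $l$. Thus, if $\rho\ge\rho_0$ is admissible, so is $2^{-1/(Kd)}\rho$. It follows that $\rho_0$ is admissible. Take $\Lambda=\sigma\rho_0^d$. ∎

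*Proof of Proposition 3.1.* Fix $l$ and an inner product with orthogonal weight spaces. Consider the $n_l=|X|(2l+1)$ operators $\hat a_m(t)$ with $a\in X$ and $|m|\le l$. By submultiplicativity and compactness, their products of length $n$ are $O((2\Lambda)^n)$ uniformly on $|t|=r$. Put $\Lambda'=4\Lambda\sqrt{n_l+1}$. The sum over all words in these operators,
$$H(t)=\sum_w(\Lambda')^{-2|w|}\,w(t)^*w(t),$$
is continuous, positive definite and weight-preserving on the circle. It satisfies $\hat a_m^*H\hat a_m\le(\Lambda')^2H$.

Choose a weight-preserving trigonometric polynomial $H_1$ with $H/2\le H_1\le2H$. Factor $H_1=G^*G$ by applying (F4) to each weight space. Then $\|G\hat a_mG^{-1}\|\le2\Lambda'$ on the circle, and hence on the disc by the maximum principle.

Now apply Lemma 3.2 to the norms $|G(t)\,\cdot\,|$ with $\kappa=2\Lambda'$ and $\rho=1$. This bounds $G\hat v_mG^{-1}$ polynomially in $l$ on a disc independent of $l$. Cauchy's estimates finish the proof. ∎

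## 4. Chains on the sphere

Let $W=V\oplus\varepsilon V$ be a deformation of the VOA $V$ over $\mathbb C[\varepsilon]/(\varepsilon^2)$. We regard $W$ as a vertex algebra **over $\mathbb C$**, and tensor products are over $\mathbb C$. It acts on $V$ through the reduction $a\mapsto\bar a$. We write $\varepsilon$ for the vector $\varepsilon\mathbf 1$.

Let $A=\mathbb C[z^{\pm1},(z-1)^{-1}]$. For $k\in\mathbb Z$, let $I_k\subset A$ consist of the functions of order at least $k$ at both $0$ and $\infty$. Put $\mathfrak d=A\otimes W$ and $\mathfrak n_k=I_k\otimes W$. For $u\in V$, define
$$Fa\cdot u=\operatorname{Res}_sF(e^s)Y[a,s]u,\qquad [F_1a,F_2b]=F_2(z)\operatorname{Res}_sF_1(ze^s)Y[a,s]b,$$
$$\nabla(Fa)=zF'a+F\,L[-1]a .$$
The vertex algebra axioms give the following rules.

* The element $[x,y]$ acts as $xy-yx$, both on $V$ and, through the bracket, on $\mathfrak d$.
* The element $\nabla x$ acts as zero on both, and $[x,\nabla y]=\nabla[x,y]$.
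* If $x\in\mathfrak n_j$ and $y\in\mathfrak n_k$, then $[x,y]\in\mathfrak n_{j+k}$ and $[x,y]+[y,x]\in\nabla\mathfrak n_{j+k}$.

Let $A_2=(A\otimes A)[(z-w)^{-1}]$. Define a boundary on $\mathfrak d\otimes V$ by $\partial(x\otimes u)=x\cdot u$. For $\psi\in A_2$ and $a,b\in W$, put
$$\begin{aligned}\partial(\psi\,a\otimes b\otimes u)=\operatorname{Res}_s\big\{&\psi(ze^s,z)\,Y[a,s]b\otimes u+\psi(e^s,z)\,b\otimes Y[a,s]u\\&-\psi(z,e^s)\,a\otimes Y[b,s]u\big\}.\end{aligned}\tag{4}$$
The Jacobi identity gives $\partial^2=0$. For $x,y\in\mathfrak d$, formula (4) reads
$$\partial(x\otimes y\otimes u)=[x,y]\otimes u+y\otimes xu-x\otimes yu .\tag{5}$$

For $k\ge1$, let $C_1^k=\mathfrak n_k\otimes V$, and let $\mathcal Z^k$ be its space of cycles. Let $C_2^k$ be spanned by the chains $\psi\,a\otimes b\otimes u$ with
$$\psi=F_1(z)F_2(w)\Big(\frac w{z-w}\Big)^r,\qquad F_1,F_2\in I_k,\quad r\ge0.\tag{6}$$
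Put
$$B^k=\partial C_2^k+\nabla\mathfrak n_k\otimes V+I_k\mathbf 1\otimes V\ \subset\ \mathcal Z^k .$$

Elements of $\mathfrak d$ act on chains by the Leibniz rule on the tensor factors. This action commutes with $\partial$, by the commutator formula. An element of $\mathfrak n_{-j}$ maps $\mathcal Z^{k+j}$ to $\mathcal Z^k$ and $B^{k+j}$ to $B^k$. By (5),
$$\mathfrak n_k\cdot\mathcal Z^k\subset B^k.\tag{7}$$

A **cutoff** of order $m$ is a function $\chi\in A$ such that $\chi-1$ vanishes to order at least $m$ at $0$, and $\chi$ vanishes to order at least $m$ at $\infty$. Cutoffs of every order exist. Define
$$\alpha(F)=\operatorname{Res}_s\,sF(e^s).$$
Up to normalization, this is the residue that measures the modular anomaly in [LZ].

Every $F\in I_k$ equals $zf'$ for some $f\in A$ regular at $0$ and $\infty$. The residue theorem gives $\alpha(F)=f(0)-f(\infty)$. In particular, $\alpha(z\chi')=1$. Moreover, if $\alpha(F)=0$, then $F\varepsilon\in\nabla\mathfrak n_k$. So the cycle $F\varepsilon\otimes u$ depends, modulo $B^k$, only on $\alpha(F)u$.

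## 5. The modular anomaly

In this section $Y_t$ is a tame deformation that is constant modulo $t^N$, conformal vector included. We let $W$ be its **leading term**, obtained by reducing modulo $t^{N+1}$ and writing $\varepsilon$ for $t^N$.

Choose $\gamma=\left(\begin{smallmatrix}1&0\\r&1\end{smallmatrix}\right)$ with $r\ge1$ and $\Theta(\gamma)_{VV}\ne0$. This is possible because the identity is a linear combination of the positive powers of any invertible matrix. Put
$$Z^\gamma=\sum_M\Theta(\gamma)_{VM}Z_M,$$
and let $\varphi(u)$ be the coefficient of $q^{-c/24}$ in $Z^\gamma(u)$.

**Proposition 5.1.** *For large $k$ there is a linear functional $\beta$ on $C_1^k/B^k$ with*
$$\beta(F\varepsilon\otimes u)=\alpha(F)\varphi(u)\qquad(F\in I_k,\ u\in V).$$

### Elliptic chains

Let $R=\mathbb C[E_4,E_6]$. Let $\wp$ and $\zeta$ be the Weierstrass functions of $s=\log z$ for the lattice $2\pi i(\mathbb Z+\tau\mathbb Z)$. For $|q|<|z|<1$,
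$$\wp=\frac{E_2}{12}+\sum_{m\ge1}m\,\frac{z^m+(q/z)^m}{1-q^m},\qquad \zeta+\frac{E_2}{12}s=-\frac12-\sum_{m\ge1}\frac{z^m-(q/z)^m}{1-q^m}.\tag{8}$$
The ring $\mathcal E=R[\wp,\wp']$ is free over $R$ with basis $1,\wp,\wp',\wp'',\dots$, the derivatives being taken in $s$. This basis remains linearly independent at $q=0$.

Let $\mathcal E_2$ be generated over $R$ by $\wp$ and $\wp'$ evaluated at $z$, $w$ and $z/w$, together with the elliptic function
$$\eta=\zeta(s_1-s_2)-\zeta(s_1)+\zeta(s_2),\qquad z=e^{s_1},\ w=e^{s_2}.$$
Laurent coefficients of these functions along the three diagonals lie in $\mathcal E$. So the formulas of Section 4 apply with $\mathcal E,\mathcal E_2$ in place of $A,A_2$. Put
$$\mathcal C=\mathcal E\otimes W\otimes V,$$
$$\mathcal B=\partial(\mathcal E_2\otimes W^{\otimes2}\otimes V)+\nabla(\mathcal E\otimes W)\otimes V+\mathcal E\mathbf 1\otimes V .$$

Grade chains by modular weight plus total $L[0]$-weight, with $\wp^{(j)}$ of weight $j+2$ and $\eta$ of weight $1$. Then $\partial$ and $\nabla$ are homogeneous, so $\mathcal B$ is spanned by homogeneous cycles. Expansion in $q$ maps $\mathcal E$ to $A[[q]]$ and $\mathcal E_2$ to $A_2[[q]]$, compatibly with $\partial$ and $\nabla$.

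**Lemma 5.2.** *Modulo $q^k$, every element of $B^k$ is congruent to a $\mathbb C[[q]]$-linear combination of elements of $\mathcal B$. Every $F\in I_k$ is congruent to $\alpha(F)\wp$ plus a $\mathbb C[[q]]$-linear combination of $1,\wp',\wp'',\dots$.*

*Proof.* The function $\sum_{n\in\mathbb Z}F(q^nz)$ is elliptic, is congruent to $F$ modulo $q^k$, and has the same principal part at $z=1$. This proves the second statement and handles the last two summands of $B^k$.

For $\psi$ as in (6), the sum $\Psi=\sum_{m,n}\psi(q^mz,q^nw)$ converges, is elliptic in both variables, and is congruent to $\psi$ modulo $q^k$. Its poles lie on the three diagonals. By partial fractions in $z$, it is a combination of $1$, $\eta$, $\wp^{(j)}(z)$ and $\wp^{(j)}(z/w)$. The coefficients are elliptic in $w$ with poles only at the origin, so they are combinations of $1$ and the $\wp^{(j)}(w)$. The resulting scalars are obtained by taking Laurent coefficients, so they are holomorphic at $q=0$. Thus $\Psi$ lies in the $\mathbb C[[q]]$-span of $\mathcal E_2$. ∎

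### Ordered $A$-cycle integrals

Let $U_i(z)=\sum U_{i,m}z^{-m}$ be series of operators on $V$, with $U_{i,m}$ lowering weight by $m$. Let $\Psi$ be one of the elliptic functions above, regarded as a function of the ratios of $n\le3$ points. Define
$$\langle\Psi\mid U_1\cdots U_n\rangle=\mathrm{CT}_{z_1,\dots,z_n}\ \Psi\cdot\operatorname{tr}_VU_1(z_1)\cdots U_n(z_n)q^{L_0},$$
with $\Psi$ expanded in $|z_1|>\dots>|z_n|>|qz_1|$. This is the formal version of the ordered $A$-cycle integral of [LZ].

Both the trace and, by (8), the function $\Psi$ are power series in the *gaps*
$$z_2/z_1,\ \dots,\ z_n/z_{n-1},\ qz_1/z_n .$$
The product of the gaps is $q$. So the bracket lies in $\mathbb C[[q]]$, and its coefficient of $q^l$ involves only $V_{\le l}$.

The bracket is cyclically invariant, because $\Psi$ is elliptic. Also, the difference between the two orders of adjacent vertex operators is given by (1). Indeed, each coefficient of $\Psi$ in the other gaps is rational in the ratio of those two points, and only finitely many coefficients contribute to a given power of $q$.

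For $a\in W$, define $\dot{\mathcal Y}(a,z)$ by
$$\mathcal Y_W(a,z)v=\mathcal Y(\bar a,z)v+\varepsilon\,\dot{\mathcal Y}(a,z)v\qquad(v\in V).$$
Define an $R$-linear map $J:\mathcal C\to\mathbb C[[q]]$ by
$$J(\Phi a\otimes u)=\langle\Phi\mid\dot{\mathcal Y}(a,z)\,\mathcal Y(u,1)\rangle .$$
Since $\dot{\mathcal Y}(\varepsilon,z)=\mathrm{id}$, formula (8) gives
$$J(\varepsilon\otimes u)=q^{c/24}Z_V(u),\qquad J(\wp\,\varepsilon\otimes u)=\frac{E_2}{12}\,q^{c/24}Z_V(u).\tag{9}$$

**Lemma 5.3.** *The map $J$ vanishes on $\mathcal B$.*

*Proof.* It kills the last two summands because $\dot{\mathcal Y}(L[-1]a,z)=z\partial_z\dot{\mathcal Y}(a,z)$ and $\dot{\mathcal Y}(\mathbf 1,z)=0$.

For the first summand, write $a,\dot a$ for the operators at $z$, write $b,\dot b$ for those at $w$, and suppress $\Psi$. Apply (1) in $V$, and the coefficient of $\varepsilon$ in (1) for $W$. The three terms of (4) contribute
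$$\langle\dot abu\rangle+\langle a\dot bu\rangle-\langle\dot bau\rangle-\langle b\dot au\rangle,\qquad \langle\dot bau\rangle-\langle\dot bua\rangle,\qquad -\langle\dot abu\rangle+\langle\dot aub\rangle .$$
Their sum is zero by cyclic invariance. ∎

**Lemma 5.4.** *There is a constant $C_1$, depending only on $V$, such that for every cycle $e\in\mathcal C$ the series $J(e)$ converges for $|q|<1$ and*
$$J(e)(\tau)=O_e\big(\exp(C_1/\operatorname{Im}\tau)\big)\qquad(0<\operatorname{Im}\tau\le1).$$

*Proof.* Write $e=\sum_i\Phi_i\,(a_i+\varepsilon b_i)\otimes u_i$ with $a_i,b_i\in V$. Put
$$P_i=\mathcal Y_t(a_i+t^Nb_i,z),\qquad U_i=\mathcal Y_t(u_i,1).$$
Work modulo $q^{l+1}$, with $G=G_l$ and $g=G^{-1}\partial_tG$. Then
$$\sum_i\big\langle\Phi_i\mid\partial_t(GP_iG^{-1})\;GU_iG^{-1}\big\rangle=\sum_i\langle\Phi_i\mid(\partial_tP_i)\,U_i\rangle+\sum_i\langle\Phi_i\mid[g,P_i]\,U_i\rangle .$$
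The first sum on the right is $Nt^{N-1}J(e)+O(t^N)$. By cyclic invariance and (1), the second equals
$$\operatorname{tr}_V\ g\;o_t\Big(\sum_i\operatorname{Res}_s\Phi_i(e^s)\,Y_t[a_i+t^Nb_i,s]u_i\Big)\,q^{L_0}.$$
This is $O(t^N)$, because $\partial e=0$.

Compare coefficients of $t^{N-1}q^l$. The Fourier coefficients of the $\Phi_i$ grow polynomially. So tameness and (2) give
$$\big|[q^l]J(e)\big|\le C_e\,l^{C_e}\,e^{C_0\sqrt l}.$$
The constant $C_0$ is independent of $e$. Summing over $l$ proves the lemma. ∎

### Proof of Proposition 5.1

Suppose that $F\varepsilon\otimes u\in B^k$ with $\alpha(F)=1$. It suffices to prove $\varphi(u)=0$ whenever $k$ exceeds a bound independent of $u$. The prescribed values of $\beta$ are then consistent, and extend linearly.

By Lemma 5.2 there is a finite relation
$$\wp\,\varepsilon\otimes u+\sum_ic_i(q)\,\varepsilon\otimes u_i+\sum_jc_j'(q)\,b_j\equiv0\pmod{q^k},$$
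with homogeneous $u_i\in V$ and $b_j\in\mathcal B$. The ring $R$ is evenly graded, and the homogeneous basis of $\mathcal E$ stays independent at $q=0$. So the relation splits according to the parity of the weight, and we may assume that all its homogeneous terms have the same parity.

Any power series is congruent modulo $q^k$ to a modular form of any sufficiently large even weight. Replace all the coefficients by such forms, including the coefficients $1$ of the homogeneous components of $u$. We obtain a *homogeneous* cycle
$$\wp\,\varepsilon\otimes\tilde u+\varepsilon\otimes\tilde u'+b\equiv0\pmod{q^k}.$$
Here $b\in\mathcal B$, the elements $\tilde u,\tilde u'\in R\otimes V$ have weights $p$ and $p+2$, and $\tilde u\equiv u\pmod{q^k}$.

The coordinates of this cycle in a homogeneous basis of $\mathcal C$ are modular forms vanishing to order at least $k$ at the cusp. So it equals $\Delta^ke$ for a cycle $e\in\mathcal C$, where $\Delta$ is the discriminant. By Lemma 5.3 and (9),
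$$\frac{E_2}{12}Z_V(\tilde u)+Z_V(\tilde u')=q^{-c/24}\,\Delta^k\,J(e).\tag{10}$$

Evaluate (10) at $\gamma\tau$, with $\tau=iy$ and $y\to\infty$. Put $j=r\tau+1$. We have $\Delta(\gamma\tau)=j^{12}\Delta(\tau)$ and $1/\operatorname{Im}\gamma\tau=r^2y+1/y$. By Lemma 5.4, the right side is $O(e^{-2\pi(k-k_0)y})$, where $k_0$ depends only on $V$ and $r$.

By (F2) and the law $E_2(\gamma\tau)=j^2E_2(\tau)+12rj/(2\pi i)$, the left side is
$$j^{p+2}\Big(f_0+\frac r{2\pi i\,j}\,f_1\Big),\qquad f_1=Z^\gamma(\tilde u),\quad f_0=\frac{E_2}{12}f_1+Z^\gamma(\tilde u').$$
Both $f_0$ and $f_1$ are convergent series in a fractional power of $q$, with exponents bounded below. Their lowest terms cannot cancel, because of the factor $1/j$. Hence $f_1=O(q^{k-k_0})$.

Since $\tilde u\equiv u\pmod{q^k}$, we get $Z^\gamma(u)=O(q^{k-k_1})$, with $k_1$ depending only on $V$ and $r$. For $k>k_1-c/24$ this gives $\varphi(u)=0$. ∎

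## 6. From the functional to a trivialization

**Proposition 6.1.** *If a functional as in Proposition 5.1 exists, then $W\cong V\otimes\mathbb C[\varepsilon]$ as graded vertex algebras over $\mathbb C[\varepsilon]$, by a map that is the identity modulo $\varepsilon$.*

For homogeneous $a\in W$ and $f\in A$, write $a\{f\}=z^{1-\operatorname{wt}a}f\,a\in\mathfrak d$. Put $Dx=\nabla(z^{-1}x)$. The definitions of Section 4 become
$$\begin{gathered}a\{f\}\cdot u=\operatorname{Res}_{z=1}f\,Y(a,z-1)u,\qquad D(a\{f\})=a\{f'\}+(Ta)\{f\},\\ [a\{f\},b\{g\}]=\sum_{j\ge0}(a_{(j)}b)\{f^{(j)}g/j!\}.\end{gathered}\tag{11}$$
Again $Dx$ acts as zero, and $[x,Dy]=D[x,y]$.

### Step 1. Two $V$-modules

Put
$$H^0=\bigcup_k\,(V/\mathfrak n_kV)^*\subset V^*,\qquad H^1=\varinjlim_k\,(\mathcal Z^k/B^k)^* .$$
Elements of $\mathfrak d$ act on these spaces, and on $V^*$, by $(x\beta)(e)=-\beta(xe)$. Each element of $H^0$ or $H^1$ is killed by some $\mathfrak n_k$; for $H^1$ this is (7). Therefore
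$$a_{(n)}\beta:=a\{\chi z^n\}\,\beta$$
is independent of the cutoff $\chi$ once its order is large, and it vanishes for large $n$.

**Lemma 6.2.** *These operators make $H^0$ and $H^1$ weak $V$-modules.*

*Proof.* The commutator formula and the identity $(Ta)_{(n)}=-na_{(n-1)}$ follow from (11), since terms containing derivatives of $\chi$ lie in $\mathfrak n_k$. The residue theorem gives $\mathbf 1_{(n)}=\delta_{n,-1}$, and clearly $\varepsilon_{(n)}=0$. It remains to prove
$$(a_{(-1)}b)_{(n)}\beta=\sum_{j\ge0}\big(a_{(-j-1)}b_{(n+j)}+b_{(n-j-1)}a_{(j)}\big)\beta .\tag{12}$$
Together these identities define a weak $W$-module on which $\varepsilon W$ acts as zero.

Let $\beta\in H^1$ be represented on $\mathcal Z^k/B^k$, and let $e\in\mathcal Z^{k'}$. For $f(z_1,z_2)\in A_2$, define $f^{ba}e$ as follows. First let $fa$ act on $e$ in the variable $z_1$, with $z_2$ as a generic parameter. Then let $b$ act in the variable $z_2$, by the same residue formulas. Define $f^{ab}e$ by the opposite order. The Jacobi identity on each tensor factor gives
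$$\big(\operatorname{Res}_sf(ze^s,z)Y[a,s]b\big)\cdot e=f^{ab}e-f^{ba}e .$$
The terms in which $a$ and $b$ act on different factors cancel. Take
$$f=\chi(z_1)\chi(z_2)\,\frac{z_1^{1-\operatorname{wt}a}\,z_2^{\,n+1-\operatorname{wt}b}}{z_1-z_2}.$$
The element acting on the left is then $(a_{(-1)}b)\{\chi^2z^n\}$ modulo $\mathfrak n_k$.

In $f^{ba}e$, substitute
$$\frac1{z_1-z_2}=\sum_{0\le j<m}\frac{z_2^j}{z_1^{j+1}}+\frac{(z_2/z_1)^m}{z_1-z_2}.$$
The remainder of $f$ has the form $F_1(z_1)F_2(z_2)\,z_1/(z_1-z_2)$. Choose $m$, and then the order of $\chi$, so large that $F_2\in I_k$. Then choose $k'$ large compared with the pole orders of $F_1$.

Apply only the first action, that of $a$, to this remainder, and adjoin $b$ as a tensor factor in the variable $z_2$. The result is a chain $e'\in C_2^k$, because $w\partial_w$ preserves polynomials in $w/(z_2-w)$. In $\partial e'$, the first two terms of (4) give the action of $b$. The third term vanishes, because the action of $a$ commutes with $\partial$ and $\partial e=0$. So the remainder contributes $\partial e'\in B^k$.

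Treat $f^{ab}e$ symmetrically. Modulo $B^k$, we obtain
$$f^{ba}e\equiv\sum_{0\le j<m}b\{\chi z^{n+j}\}\,a\{\chi z^{-j-1}\}\,e,\qquad f^{ab}e\equiv-\sum_{0\le j<m}a\{\chi z^j\}\,b\{\chi z^{n-j-1}\}\,e .$$
Applying $\beta$ gives (12). For $H^0$, use the same computation with $e\in V$. The remainders then lie in $\mathfrak n_kV$. ∎

Define $\mathrm{ev}:H^1\to V^*$ by $\mathrm{ev}(\beta)(u)=\beta(F\varepsilon\otimes u)$, where $F\in I_k$ and $\alpha(F)=1$. Since $[x,F\varepsilon]=0$, this map commutes with $\mathfrak d$. It is therefore a $V$-module map into $H^0$. By hypothesis, its image contains $\varphi$.

Let $M$ be an irreducible module, $m\in M$, and $m'$ an element of the graded dual. Put $\varphi_{m',m}(u)=\langle m',Y(u,1)m\rangle$. The residue theorem shows that $\varphi_{m',m}\in H^0$ and
$$a_{(n)}\varphi_{m',m}=\varphi_{m',\,a_{(n)}m}.$$
In particular, $\varphi_0(u)=\operatorname{tr}_{V_0}o(u)$ is the vacuum vector of a copy of $V$ in $H^0$. The functional $\varphi$ equals $\Theta(\gamma)_{VV}\varphi_0$ plus terms in the isotypic components of modules $M\not\cong V$.

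By (F1), the image of $\mathrm{ev}$ contains $\varphi_0$, and $\mathrm{ev}$ splits over its image. We obtain a class $\beta\in H^1$ and a $V$-module map $\pi:H^0\to V$ with
$$a_{(n)}\beta=0\quad(a\in W,\ n\ge0),\qquad \mathrm{ev}(\beta)=\varphi_0,\qquad \pi(\varphi_0)=\mathbf 1.\tag{13}$$
Represent this class by a functional $\beta$ on $C_1^k/B^k$.

### Step 2. A cocycle with values in $V$

Let $\mathfrak h\subset\mathfrak d$ be spanned by the $a\{f\}$ with $f$ regular at $0$ and $z^{1-\operatorname{wt}a}f$ of order at least $k$ at $\infty$. It contains $\mathfrak n_k$ and is closed under the bracket and under $D$.

By (13), every $x\in\mathfrak h$ kills the class of $\beta$. So $x\beta$ factors through $\partial$ on $C_1^{k'}$ for large $k'$. That is, there is $\nu_x\in V^*$ with
$$(x\beta)(n\otimes u)=-\nu_x(nu)\qquad(n\in\mathfrak n_{k'}).$$
For $x\in\mathfrak n_k$ we may take $\nu_x=\beta(x\otimes\,\cdot\,)$ and $k'=k$, by (5). Extend this choice linearly to $\mathfrak h$, and put
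$$\xi(x,y)=x\nu_y-y\nu_x-\nu_{[x,y]}\in V^*.$$

By construction, $\xi(x,n)=0$ for $n\in\mathfrak n_{k'}$ with $k'$ large. Also $\xi(n,x)=0$, since $[x,n]+[n,x]\in\nabla\mathfrak n_k$. One $k'$ works for all $x$ with coefficients in a given $W_{\le p}$, because those $x$ span a finite-dimensional space modulo $\mathfrak n_k$.

Expanding the definition gives
$$x\xi(y,n)-y\xi(x,n)+n\xi(x,y)-\xi([x,y],n)-\xi(y,[x,n])+\xi(x,[y,n])=0\tag{14}$$
for all $x,y,n\in\mathfrak h$. Taking $n\in\mathfrak n_{k'}$ with $k'$ large shows that $\xi(x,y)\in H^0$. Since $Dx$ acts as zero, also $\nu_{Dx}\in H^0$.

Let $\mathfrak p$ be the span of the $a\{f\}$ with $f\in\mathbb C[z]$. It acts on $V$ by $a\{z^n\}\circ v=\bar a_{(n)}v$. A *lift* of $x\in\mathfrak p$ is an element $\tilde x\in\mathfrak h$, with coefficients of bounded weight, that agrees with $x$ to high order at $0$ and vanishes to high order at $\infty$. An example is $\chi x$. Define
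$$\bar\xi(x,y)=\pi\,\xi(\tilde x,\tilde y),\qquad \theta(x)=\pi\,\nu_{D\tilde x}.$$
These do not depend on the lifts, by the vanishing statements above and because $\nu$ kills $\nabla\mathfrak n_k$. For the same reasons, $\bar\xi(a\{z^m\},b\{z^n\})$ and $\theta(a\{z^m\})$ are nonzero for only finitely many exponents.

The bracket and $D$ take lifts to lifts. So $\bar\xi$ satisfies (14) for the action $\circ$, and the definition of $\xi$ gives
$$\bar\xi(Dx,y)=-y\circ\theta(x),\qquad \bar\xi(x,Dy)=x\circ\theta(y)-\theta([x,y]).\tag{15}$$
Finally, $D(\varepsilon\{\chi\})=z\chi'\varepsilon$ and $D(\mathbf 1\{\chi\})=z\chi'\mathbf 1$. By (13) and the definition of $B^k$,
$$\theta(\varepsilon\{1\})=\mathbf 1,\qquad\theta(\mathbf 1\{1\})=0.\tag{16}$$

### Step 3. The derivation

Let $\omega$ be the conformal vector of $W$, and put $L=\omega\{1\}$. For $x=a\{f\}$, write $x'=a\{f'\}$. Then $L\circ v=Tv$ and $[L,x]=Dx-x'$. Set
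$$S(x)=\bar\xi(L,x)+\theta(x).$$
Equation (14) for the triple $(L,x,y)$, together with (15), gives
$$x\circ S(y)-y\circ S(x)-S([x,y])=T\bar\xi(x,y)+\bar\xi(x',y)+\bar\xi(x,y').$$
Take $x=a\{e^{\lambda z}\}$ and $y=b\{e^{\mu z}\}$. Write $S_\lambda(a)=S(a\{e^{\lambda z}\})$ and $[a_\lambda b]=\sum_{n\ge0}\lambda^na_{(n)}b/n!$. We get
$$[\bar a_\lambda S_\mu(b)]-[\bar b_\mu S_\lambda(a)]-S_{\lambda+\mu}([a_\lambda b])\in(T+\lambda+\mu)\,V[\lambda,\mu].$$
Substitute $\mu=-\lambda-T$, with $T$ acting on the left. By sesquilinearity and skew-symmetry, the map
$$\delta:W\to V,\qquad \delta(a)=\sum_n\frac{(-T)^n}{n!}S(a\{z^n\}),$$
satisfies
$$\delta[a_\lambda b]=[\delta(a)_\lambda\bar b]+[\bar a_\lambda\delta(b)].\tag{17}$$

Replace $\delta$ by its weight-preserving component, which still satisfies (17). For $a\in W_0$ we have $a\{1\}=D(a\{z\})$ and $[L,a\{z\}]=0$. So (15) gives $\bar\xi(L,a\{1\})\in TV$, which has no component of weight zero. Now (16) yields
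$$\delta(\mathbf 1)=0,\qquad\delta(\varepsilon)=\mathbf 1 .$$

We claim that $\delta$ is a derivation for all products. Put
$$Q_m(a,b)=\delta(a_{(m)}b)-\delta(a)_{(m)}\bar b-\bar a_{(m)}\delta(b).$$
By (17), $Q_m=0$ for $m\ge0$. The commutator formula then gives, for $x\in W$ and $n\ge0$,
$$\bar x_{(n)}Q_m(a,b)=Q_m(a,x_{(n)}b)+\sum_j\binom nj\,Q_{m+n-j}(x_{(j)}a,b).$$
Induct on the weight of $Q_m(a,b)$. In weight zero, the only case with $m<0$ is $m=-1$ and $a,b\in W_0$, which is immediate. In positive weight, the inductive hypothesis shows that $Q_m(a,b)$ is killed by every weight-lowering mode, so it vanishes. This proves the claim.

In particular, $\delta(\varepsilon a)=\bar a$. So $a\mapsto\bar a+\varepsilon\,\delta(a)$ is the required isomorphism. This proves Proposition 6.1. ∎

**Corollary 6.3.** *Every tame formal deformation of $V$ is trivial.*

*Proof.* Suppose the products are constant modulo $t^N$. We first check that the conformal vector is too. If its first nonconstant coefficient $v\in V_2$ occurred below order $N$, then $v_{(0)}=v_{(1)}=0$. Skew-symmetry gives $0=v_{(1)}\omega=2v-TL_1v$. So $v=Tj$ with $j\in V_1$ and $j_{(0)}=-v_{(1)}=0$. By (F3), $v=0$.

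Propositions 5.1 and 6.1 now give a change of basis, congruent to the identity modulo $t^N$, that makes the products constant modulo $t^{N+1}$. The new deformation is still tame. Iterating, the changes of basis converge $t$-adically. ∎

## 7. Proofs of the theorems

Now choose any $d\ge2$ such that $V$ is strongly generated by a homogeneous basis $X$ of $V_1\oplus\dots\oplus V_d$. Extend $\{\mathbf 1\}\cup X$ to a homogeneous basis of $V_{\le2d}$.

For a VOA structure $U$ on the graded space $V$, let $\mu(U)$ record the conformal vector and all products with inputs and output in $V_{\le2d}$. This is a point of a finite-dimensional affine space $\mathbb M$. The group $\mathbf G=\prod_{n=1}^{2d}GL(V_n)$ acts on $\mathbb M$. Let $\mathcal O=\mathbf G\,\mu(V)$. This orbit is open in its Zariski closure $\overline{\mathcal O}$.

A *word* is a product of modes of elements of $X$. A *monomial* is a product of creation modes of $X$ applied to $\mathbf 1$. Choose monomials forming a basis of $V_{\le2d}$. Let $\Omega\subset\mathbb M$ be the principal open set on which the same expressions form a basis. It is defined over $\mathbb Q$.

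**Lemma 7.1.** *Let $U$ be a VOA structure on $K\otimes V$, with the given grading and vacuum, over a commutative $\mathbb C$-algebra $K$.*

1. *If $\mu(U)\in\Omega(K)$, then every word applied to $\mathbf 1$ is a combination of monomials, whose coefficients are universal elements of $\mathbb Q[\Omega]$ evaluated at $\mu(U)$.*
2. *If $\mu(U)\in\mathbf G(K)\,\mu(V)$, then $U$ is isomorphic to the constant VOA $K\otimes V$.*

*Proof.* (1) Induct on the sum of the weights of the generators in the word. Move an annihilation mode to the right until it kills $\mathbf 1$. Each commutator involves vectors $x_{(j)}y$ of weight less than $\operatorname{wt}x+\operatorname{wt}y\le2d$. These are $\mathbb Q[\Omega]$-combinations of the chosen monomials. Their modes expand, by normal ordering, into words to which the inductive hypothesis applies. The grading leaves only finitely many terms.

(2) We may assume $\mu(U)=\mu(V)$. Choose monomials $m_j$ forming a basis of $V_n$. By simplicity, there are combinations of words $w_i$ with $w_im_j=\delta_{ij}\mathbf 1$. By (1), the same relations hold in $U$. The square matrix formed by the $m_j$ in $U_n$ thus has a left inverse, so they are a basis of $U_n$. Coordinates in this basis are computed by the $w_i$. By (1) again, the modes of $X$ have the same matrices in $U$ as in $V$. ∎

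**Proposition 7.2.** *Let $U$ be as in Lemma 7.1(1). Suppose that the image $S$ of $\mathbb C[\Omega]\to K$ is a domain, and that $\Sigma=\operatorname{Spec}S$ contains $\mu(V)$. Then $\Sigma\subset\overline{\mathcal O}$.*

*Proof.* By Lemma 7.1, the $S$-span $U_S$ of the monomials is a VOA over $S$. Its weight spaces are finitely generated, and equal $S\otimes V_n$ for $n\le2d$.

Let $P_n$ be the matrix pairing monomials of weight $n$ with words that lower weight by $n$. Its entries lie in $S$. Since it factors through $K\otimes V_n$, its minors of size $\dim V_n+1$ vanish.

If $\Sigma\not\subset\overline{\mathcal O}$, choose a holomorphic arc $\mu(t)$ in $\Sigma$ with $\mu(0)=\mu(V)$ that is not contained in $\overline{\mathcal O}$. It gives a homomorphism from $S$ to the ring $O$ of functions holomorphic near a closed disc. This ring is a principal ideal domain.

Let $U'$ be the quotient of $U_S\otimes_SO$ by the graded ideal of vectors killed by every word that takes them to weight zero. Each $U_n'$ is the column module of $P_n$ over $O$. It is therefore free of rank at most $\dim V_n$.

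At $t=0$, the matrix $P_n$ becomes the pairing matrix of $V$. By simplicity, $U'/tU'$ surjects onto $V$. So the ranks are exactly $\dim V_n$, and $U'$ is a holomorphic family with central fibre $V$ and with $\mu(U')=\mu(t)$.

By Proposition 3.1 and Corollary 6.3, this family is formally trivial. Hence every polynomial vanishing on $\mathcal O$ vanishes on the arc, a contradiction. ∎

**Proof of Theorem A.** Take $K=\mathbb C[[t]]$, or the ring of holomorphic functions on a small polydisc about the given point. By Proposition 7.2, $\mu(U)$ lies in $\overline{\mathcal O}$. It therefore lies in $\mathcal O$, after shrinking the polydisc in the holomorphic case. The orbit map $\mathbf G\to\mathcal O$ is smooth, so $\mu(U)$ lifts to $\mathbf G(K)$, after shrinking again, with value $1$ at the centre. Apply Lemma 7.1(2). ∎

**Proof of Theorem B.** Suppose there are infinitely many pairwise non-isomorphic such algebras $V^{(i)}$. Identify their graded spaces and vacua. Choose a minimal closed subset $\Sigma'\subset\mathbb M$ containing infinitely many of the points $\mu(V^{(i)})$, and discard the other indices. Then $\Sigma'$ is irreducible, and each proper closed subset contains only finitely many of these points.

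Let $V$ be one of the remaining algebras, and discard the finitely many points outside its set $\Omega$. Apply Proposition 7.2 to the graded product of the $V^{(i)}$, a VOA over $K=\prod_i\mathbb C$. Here $\Sigma=\Sigma'\cap\Omega$, so $\Sigma'\subset\overline{\mathcal O}$.

Thus $\mathcal O\cap\Sigma'$ is open and nonempty in $\Sigma'$. It contains all but finitely many of the $\mu(V^{(i)})$. By Lemma 7.1(2), the corresponding algebras are isomorphic to $V$, a contradiction. ∎

**Proof of Theorem C.** Twisting $V$ by a field automorphism of $\mathbb C$ preserves regularity, the graded dimension and the weights of strong generators. By Theorem B, $\overline{\mathcal O}$ has finitely many conjugates under $\operatorname{Aut}(\mathbb C)$. The coefficients of a reduced Gröbner basis of its ideal then have finite orbits, so they are algebraic. Hence $\overline{\mathbb Q}$-points are dense in $\overline{\mathcal O}$, and one of them lies in $\mathcal O$.

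After a change of basis, $\mu(V)$ has coordinates in a number field $E$. Choose $X$ and $\Omega$ for this basis. By Lemma 7.1(1), the $E$-span of the monomials is a VOA over $E$. By simplicity, the linear relations among monomials of weight $n$ are exactly the relations among the columns of $P_n$, whose entries lie in $E$. So this span is an $E$-form of $V$.

Finally, these matrices determine the weight spaces of $V$ and the action of the modes of $X$. So $V$ is determined by $d$, the dimensions of $V_0,\dots,V_{2d}$, and a point of $\mathbb M(\overline{\mathbb Q})$. There are countably many such data. ∎

## References

[ABD] T. Abe, G. Buhl, C. Dong, *Rationality, regularity, and $C_2$-cofiniteness*, Trans. Amer. Math. Soc. 356 (2004).

[BD] A. Beilinson, V. Drinfeld, *Chiral Algebras*, AMS, 2004.

[BKV] B. Bakalov, V. Kac, A. Voronov, *Cohomology of conformal algebras*, Comm. Math. Phys. 200 (1999).

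[BN] Butson and Nair, *On the deformation theory of chiral quantizations*, arXiv:2606.27341.

[DLM] C. Dong, H. Li, G. Mason, *Modular-invariance of trace functions in orbifold theory and generalized Moonshine*, Comm. Math. Phys. 214 (2000).

[GN] M. Gaberdiel, A. Neitzke, *Rationality, quasirationality and finite W-algebras*, Comm. Math. Phys. 238 (2003).

[Han] J. Han, *Inner derivations and automorphism groups of vertex operator algebras*, arXiv:2611.28814.

[Hu] Y.-Z. Huang, *Some open problems in mathematical two-dimensional conformal field theory*, arXiv:1606.04493.

[LQ] A. Linshaw, F. Qi, *Deformation rigidity of some simple affine VOAs*, arXiv:2601.12017.

[LZ] S. Li, J. Zhou, *Regularized integrals on Riemann surfaces and modular forms*, arXiv:2008.07503.

[PR] F. Popov, L. Rastelli, *Vertex operator algebras in Lean: a formal library and its companion book*, arXiv:2611.06616.

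[Ro] M. Rosenblum, *Vectorial Toeplitz operators and the Fejér–Riesz theorem*, J. Math. Anal. Appl. 23 (1968).

[RS] G.-C. Rota, G. Strang, *A note on the joint spectral radius*, Indag. Math. 22 (1960).

[vEH] J. van Ekeren, R. Heluani, *The first chiral homology group*, Comm. Math. Phys. 405 (2024).

[Zhu] Y. Zhu, *Modular invariance of characters of vertex operator algebras*, J. Amer. Math. Soc. 9 (1996).
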